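\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cor}{\mathbf{k}}
\newcommand{\sht}{\mathscr{T}}
\newcommand{\shc}{\mathscr{C}}
\newcommand{\shd}{\mathscr{D}}
\newcommand{\shh}{\mathscr{H}}
\newcommand{\shn}{\mathscr{N}}
\newcommand{\shq}{\mathscr{Q}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\shom}{\mathscr{H}\!om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ms}{ms}
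\DeclareMathOperator{\SSi}{SS}
\DeclareMathOperator{\sign}{sign}
\newcommand{\step}[1]{\medskip\noindent(#1)}

\begin{document}

\title{Microlocal theory of sheaves and Chern classes of topological symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a homeomorphism between symplectic manifolds which is locally a uniform limit of symplectic embeddings preserves the class of the symplectic form and the rational Chern classes, and we extend these classes to topological symplectic manifolds. We also show that a closed smooth manifold carrying a topological symplectic structure satisfies Hirzebruch's congruence between Euler characteristic and signature. In dimension four, such a manifold is therefore almost complex as soon as it is simply connected or indefinite.
\end{abstract}

\section*{Introduction}

In~\cite{GS}, S.~Guillermou and P.~Schapira give an account of Tamarkin's sheaf-theoretic method~\cite{Ta} and study the torsion objects of his category. Torsion has since become a way to measure the distance between sheaves~\cite{AI20}, and hence a tool of $C^0$ symplectic geometry: uniform limits of Hamiltonian diffeomorphisms of a cotangent bundle act on the Tamarkin category~\cite{AI24,GV}. Here we make this action local, and we use it to recover topological invariants of a symplectic manifold from its $C^0$ structure alone.

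\medskip
A homeomorphism between open subsets of $\R^{2n}$ is \emph{symplectic} if, near each point, it is a uniform limit of smooth symplectic embeddings. A \emph{topological symplectic manifold} is a topological manifold with an atlas whose transition maps are symplectic homeomorphisms (see~\cite{BO,Jo}). It is oriented. These notions come from the Gromov--Eliashberg theorem, by which a diffeomorphism that is symplectic in this sense preserves the symplectic form. But a symplectic homeomorphism need not have a derivative, its local approximations need not patch together, and it can shrink the area of a symplectic disc~\cite{BO}. So neither the form nor the complex structure of the tangent bundle has an evident meaning on such a manifold.

Our first result (Theorem~\ref{th:main}) is a symplectic counterpart of Novikov's theorem on Pontryagin classes~\cite{No}. \emph{Every symplectic homeomorphism $\varphi\colon(M,\omega)\to(M',\omega')$ between smooth symplectic manifolds satisfies}
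\[
\varphi^*[\omega']=[\omega]\ \text{ in }H^2(M;\R),\qquad
\varphi^*c_i(M')=c_i(M)\ \text{ in }H^{2i}(M;\Q)\ \text{ for all }i.
\]
More generally, these classes extend naturally to all topological symplectic manifolds. In particular Chern numbers are $C^0$ symplectic invariants.

Our second result (Theorem~\ref{th:congruence}) is an obstruction to existence. \emph{If a closed topological symplectic manifold $M$ of dimension $4l$ is homeomorphic to a smooth manifold, then}
\[
\chi(M)\equiv(-1)^l\sign(M)\pmod 4.
\]
For almost complex manifolds this congruence is due to Hirzebruch. It follows that a closed simply connected smooth $4$-manifold with a topological symplectic structure is almost complex. It also follows that $\C P^2\#\C P^2$, $K3\#K3$ and $T^4\#T^4$ have no such structure, although they have cohomology classes of positive square.

The idea is the following. A local symplectic homeomorphism acts canonically on kernels, by conjugation. Hence the local categories of kernels glue along the diagonal of $M\times M$. Each permutation of the factors of $M^m$ then defines an object, and the morphisms between these objects form equivariant spherical fibrations on $M$. If $M$ is smooth, they are the fibrations of $TM\otimes_\C W$ for certain representations $W$ of cyclic groups. The groups $\Z/3^r$ detect the odd components of the Chern character, and Novikov's theorem gives the even ones. The group $\Z/4$ provides a square root of $-1$, which yields the congruence.

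\medskip
Joksimovi\'c~\cite{Jo} treated atlases with Lipschitz transition maps, for which differential forms are still available. Cristofaro-Gardiner and Zhang~\cite{CZ} showed that topological symplectic manifolds have bi-Lipschitz structures, which restricts nothing for manifolds that are already smooth. The closest sheaf-theoretic result is that of Asano, Ike, Kuo and Li~\cite{AIKL}: global contact homeomorphisms of a cosphere bundle preserve the Maslov data of Legendrians. We know of no earlier proof of either of our two theorems.

Several of our tools have antecedents. Exchanging two factors in order to control a $C^0$-small map is a trick used in~\cite{BHS}. Gluing microlocal categories goes back to the quantization stacks of Kashiwara and of Polesello--Schapira~\cite{PS}. Cyclic groups were used in the Tamarkin category by Chiu~\cite{Ch}. Our fibrations are sheaf-theoretic versions of the obstruction bundles of Chen and Ruan~\cite{CR}.

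\medskip
The paper is organized as follows.

Section~\ref{sec:tam} recalls the Tamarkin category and the limits defined by torsion.

Section~\ref{sec:simple} computes morphisms between simple sheaves.

Section~\ref{sec:quant} quantizes local symplectic homeomorphisms.

Section~\ref{sec:glue} glues the categories of kernels and constructs the equivariant fibrations.

Sections~\ref{sec:classes} and~\ref{sec:cong} prove the two theorems.

\medskip
We do not prove that $[\omega]^n\neq0$ on a closed topological symplectic manifold, nor that $c_n$ is its Euler class. Nor do we decide whether such a manifold always admits a smooth symplectic structure.

\section{The Tamarkin category}\label{sec:tam}

Sheaves take values in spectra, $\cor$ is the sphere spectrum, and categories are $\infty$-categories. The results of~\cite{KS,GKS,GS} that we quote hold in this setting, thanks to the non-characteristic deformation lemma of~\cite{RS}; see~\cite{KSZ,Zh}. We cite~\cite{GS} in its arXiv numbering.

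\subsubsection*{Localization and kernels}
Let $Y$ be a manifold, $(t;\tau)$ the coordinates on $T^*\R$, and $\rho(y,t;\xi,\tau)=(y;\xi/\tau)$ for $\tau>0$. The Tamarkin category $\sht(T^*Y)$ is the left orthogonal of the sheaves on $Y\times\R$ with microsupport in $\{\tau\le0\}$. For an object $F$, let $\ms(F)$ be the closure of $\rho(\SSi(F)\cap\{\tau>0\})$. If $A$ is a sheaf on $Y$, we still write $A$ for $A\boxtimes\cor_{[0,\infty[}$.

Convolution in $t$ makes $\sht(T^*Y)$ a module over $\sht=\sht(\mathrm{pt})$. External products and compositions of kernels include this convolution, and $\Delta$ is the identity kernel. A \emph{functor} between $\sht$-modules is always $\sht$-linear and colimit preserving. Every $\sht$-module has translations $T_c$ and morphisms $\tau_c\colon\id\to T_c$ for $c\geq0$.

For $O\subset T^*Y$ open, $\sht(O)$ is the quotient of $\sht(T^*Y)$ by the objects with $\ms(F)\cap O=\emptyset$. A statement holds \emph{on $O$} if it holds in $\sht(O)$, and \emph{near $p$} if it holds on some neighborhood of $p$. We denote by $\shom(F,G)$ the sheaf on $T^*Y$ associated with $O\mapsto\Hom_{\sht(O)}(F,G)$. It is supported in $\ms(F)\cap\ms(G)$.

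By~\cite{KSZ,Zh}, the quotient functor $q_O$ has a fully faithful left adjoint functor $\iota_O$, and external products and kernels induce equivalences
\begin{equation}\label{eq:kunneth}
\sht(O)\otimes_\sht\sht(O')\simeq\sht(O\times O'),\qquad
\mathrm{Fun}(\sht(O),\sht(O'))\simeq\sht(O'\times O^a),
\end{equation}
where $O^a$ is the antipodal set. The kernel $P_O$ of $\iota_Oq_O$ satisfies $\ms(P_O)\subset\overline O\times\overline O{}^a$, and $P_O\to\Delta$ is an isomorphism on $T^*Y\times O^a$.

\subsubsection*{Lenses}
Let $V$ be a vector space, $p=(0;0)\in T^*V$ and $\tilde p=(0,0;0,1)\in T^*(V\times\R)$. A \emph{lens} is a sheaf $F_f=\cor_{\{0\le t<f(x)\}}$, where $f\geq0$ is a smooth radial bump function with a single critical point in the ball $\{f>0\}$, and $f(0)>0$, $df(0)\neq0$. It is \emph{small} if the support and the $C^1$ norm of $f$ are small. The natural morphism $e\colon F_f\to\cor_V$ has cone $\cor_{\{t\ge f\}}$, so it is an isomorphism near $p$. For a sheaf $A$ on $V$ and $c\ge0$, we have
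\begin{equation}\label{eq:lenshom}
\Hom(F_f,T_cA)\simeq\Gamma(\{f>c\};A).
\end{equation}
By~\cite[Lem.~3.2]{GV}, for every neighborhood $\Omega$ of $\tilde p$, all sufficiently small lenses satisfy
\begin{equation}\label{eq:lens}
\Hom(F_f,G)\simeq0\quad\text{for all sheaves $G$ with }\SSi(G)\cap\Omega=\emptyset.
\end{equation}
In particular, if $p\in O$, small lenses belong to the image of $\iota_O$.

\subsubsection*{Quantized symplectomorphisms}
A \emph{quantization} of a symplectomorphism $\Psi$ of $T^*V$ is an invertible kernel $K$ with the following property. For every manifold $Y$, composition with $K$ transforms the part $\{\tau>0\}$ of the microsupports of objects of $\sht(T^*(V\times Y))$ by a homogeneous lift of $\Psi\times\id$ commuting with translations in $t$; and likewise for composition on the right. Quantizations are stable under composition, inversion, external product, shift and $T_c$.

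Every compactly supported Hamiltonian diffeomorphism has a quantization, by~\cite{GKS} and~\cite[Prop.~3.29]{GS}. Recall also that a symplectic embedding of a closed ball in $T^*V$ extends to such a diffeomorphism.

\subsubsection*{Torsion and limits}
An object $F$ of $\sht(O)$ is \emph{$\varepsilon$-torsion} if $\tau_\varepsilon(F)=0$. For two sequences, we write $F_j\sim G_j$ if there are $\varepsilon_j\to0$ and, for large $j$, morphisms $F_j\to T_{\varepsilon_j}G_j$ with $\varepsilon_j$-torsion cones. A single object is regarded as a constant sequence. Through~\eqref{eq:kunneth}, the relation $\sim$ also applies to functors. The next two lemmas are known~\cite{AI20,AI24,GV}; we include short proofs.

\begin{lemma}\label{lem:limits}
\begin{enumerate}[\rm(i)]
\item $F_j\sim G_j$ if and only if there are $\varepsilon_j\to0$ and morphisms $F_j\to T_{\varepsilon_j}G_j$, $G_j\to T_{\varepsilon_j}F_j$ whose two composites are $\tau_{2\varepsilon_j}$. The relation $\sim$ is an equivalence relation, and it is preserved by any sequence of functors.
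\item If $F\sim0$, then $F\simeq0$. For every $G$ we have $G\simeq\varprojlim_{c\downarrow0}T_cG$.
\item Assume $F_{j_i}\sim F_{l_i}$ for all sequences $j_i,l_i\to\infty$. Then a subsequence satisfies $F_j\sim F$ for some object $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The arguments of~\cite[Lem.~5.3, Cor.~5.5]{GS} show that orders of torsion add in a cofibre sequence. They also show that a morphism with $\varepsilon$-torsion cone is invertible up to $\tau_{2\varepsilon}$, and that a morphism invertible up to $\tau_\varepsilon$ has $2\varepsilon$-torsion cone. This gives (i).

\step{ii} If $F\sim0$, then $F\simeq\varinjlim T_{-1/j}F$ is a colimit along null morphisms, hence is zero. Next, a sequential limit or colimit of $\varepsilon$-torsion objects is $2\varepsilon$-torsion, being the fibre of a map of products or the cone of a map of sums. So the cone of $G\to\varprojlim T_cG$ is $\varepsilon$-torsion for all $\varepsilon>0$, and it vanishes.

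\step{iii} After extraction we have morphisms $F_j\to T_{2^{-j}}F_{j+1}$ with $2^{-j}$-torsion cones. Let $F$ be the colimit of the objects $T_{-2^{1-j}}F_j$. The cone of $T_{-2^{1-j}}F_j\to F$ is $2^{2-j}$-torsion.
\end{proof}

\begin{lemma}\label{lem:propag}
Let $(\theta;\eta)$ be the coordinates on $T^*\R$. Let $G_j\in\sht(T^*(Y\times\R))$ satisfy $\ms(G_j)\subset\{|\eta|\le\varepsilon_j\}$, with $0<\varepsilon_j\to0$. Then $G_j|_{\theta=a}\sim G_j|_{\theta=b}$ for all $a,b$.
\end{lemma}
\begin{proof}
In the $(\theta,t)$-plane, put $\gamma=\{t\ge2\varepsilon_j|\theta|\}$ and $\gamma_0=\{\theta=0,\,t\ge0\}$. By~\cite[Cor.~3.14, Lem.~3.16]{GS}, the convolution $G_j\star\cor_{\gamma\setminus\gamma_0}$ has microsupport in $\{\tau=0\}$. Hence $G_j\simeq G_j\star\cor_\gamma$. Thus $G_j|_{\theta=a}$ is the composition of $G_j$ with $\cor_{\{t\ge2\varepsilon_j|\theta-a|\}}$. The result follows, since $2\varepsilon_j|\theta-a|$ and $2\varepsilon_j|\theta-b|$ differ by at most $2\varepsilon_j|a-b|$.
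\end{proof}

\section{Simple sheaves}\label{sec:simple}

We keep the notations $V$, $p$, $\tilde p$.

\begin{lemma}\label{lem:zero}
\begin{enumerate}[\rm(i)]
\item For a sheaf $A$ on $V$, the natural morphism $A\to\shom(\cor_V,A)|_V$ is an isomorphism.
\item Assume that, above a neighborhood of $p$, $\SSi(G)\cap\{\tau>0\}\subset\{t=0,\ \xi=0\}$. Then $G\simeq\ell\otimes\cor_V$ near $p$, for some spectrum $\ell$.
\item If $G\sim\cor_V$ on a neighborhood $O$ of $p$, then $G\simeq\cor_V$ near $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We compare homotopy groups of stalks at $p$. A germ of morphism from $\cor_V$ to $A$ is a diagram $\cor_V\to A'\leftarrow A$ whose second arrow is invertible near $p$. By~\eqref{eq:lens}, its composite with $e$ lifts to $F_f\to A$ for a small lens. By~\eqref{eq:lenshom} this lift comes from a section of $A$ near $0$, whence surjectivity. If a section of $A$ gives the zero germ, the corresponding morphism factors through an object which is zero near $p$. It then vanishes on small lenses, so the section is zero near $0$.

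\step{ii} By~\cite[Prop.~6.6.1]{KS} there are morphisms of sheaves $\ell\otimes\cor_V\to H\leftarrow G$ whose cones have microsupports missing $\tilde p$. By~\eqref{eq:lens}, the morphism $\ell\otimes F_f\to H$ lifts to $G$ for a small lens. The microsupport of the cone of this lift misses $\tilde p$. Above a neighborhood of $p$ it is contained in $\{t=0,\ \xi=0\}$. Hence this cone is zero near $p$.

\step{iii} We work in $\sht(O)$ with a small lens $F_f$. By~\eqref{eq:lenshom}, $\pi_0\Hom(F_f,T_c\cor_V)$ is infinite cyclic, generated by $\tau_ce$, for $0\le c<\max f$. Put $H(c)=\pi_0\Hom(F_f,T_cG)$.

Choose $\varepsilon_i\downarrow0$ and $u_i\colon\cor_V\to T_{\varepsilon_i}G$, $v_i\colon G\to T_{\varepsilon_i}\cor_V$ as in Lemma~\ref{lem:limits}~(i). Put $x_i=u_ie\in H(\varepsilon_i)$. For large $i$, $v_ix_{i+1}$ is an integer $d$ times the generator. Applying $u_i$ gives $x_{i+1}=d\,x_i$ in $H(3\varepsilon_i)$. Applying then $v_{i+1}$ gives $d=\pm1$. After changing signs, the $x_i$ define an element of $\varprojlim H(3\varepsilon_i)$. By Lemma~\ref{lem:limits}~(ii) and the Milnor sequence, it comes from a morphism $x\colon F_f\to G$.

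On the neighborhood of $p$ where $e$ is invertible, the relations $\tau_{3\varepsilon_i}x=\tau_{2\varepsilon_i}u_ie$ show that the cone of $x$ is $\sim0$. So it vanishes there.
\end{proof}

\begin{definition}
Let $L$ be a germ of smooth Lagrangian submanifold at $z\in T^*V$. An object $F$ is \emph{simple along $L$ at $z$} if $K\circ F\simeq\cor_V$ near $p$, for some quantization $K$ of a symplectomorphism sending $(L,z)$ to $(V,p)$.
\end{definition}

Above a neighborhood of $z$, the microsupport of a simple object is the cone over one Legendrian lift of $L$. We call \emph{height} of $F$ the value of $t$ on this lift above $z$.

\begin{proposition}\label{pro:simple}
\begin{enumerate}[\rm(i)]
\item Two objects simple along $L$ at $z$, of the same height, are isomorphic near $z$ up to shift. If $F$ is simple at $z$ and $G\sim F$ near $z$, then $G\simeq F$ near $z$.
\item The objects $\cor_{\{t+f\ge0\}}$, for $f$ smooth, and $\cor_N$, for $N\subset V$ a linear subspace, are simple.
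\item Two quantizations of symplectomorphisms with the same germ at $z$ define, up to shift and translation, isomorphic functors near $z$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By Lemma~\ref{lem:zero}~(ii), $F\simeq\ell\otimes F'$ and $F'\simeq\ell'\otimes F$. By Lemma~\ref{lem:zero}~(i), $\ell\otimes\ell'\simeq\cor$, so $\ell$ is a sphere. The second assertion is Lemma~\ref{lem:zero}~(iii).

\step{ii} For the first object, use the change of variable $t\mapsto t+f(x)$. For the second, Lemma~\ref{lem:zero}~(ii) gives $\cor_N\simeq\ell\otimes F$ with $F$ simple. By~\cite[Prop.~6.6.1]{KS}, $F\simeq\ell'\otimes\cor_N$ microlocally at the point of the Legendrian above $z$. Taking microlocal stalks gives $\ell\otimes\ell'\simeq\cor$.

\step{iii} Up to translation, $K'^{-1}\circ K$ has the same microsupport as $\Delta$ above a neighborhood of $(z,z^a)$. Since $\Delta$ is simple, this kernel is $\ell\otimes\Delta$ there. The same holds for its inverse, so $\ell$ is a sphere.
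\end{proof}

Call a triple $(L_1,L_2,L_3)$ of affine Lagrangian subspaces through $z$ \emph{split} if, in suitable affine symplectic coordinates, it is $(V,T^*_{N_2}V,T^*_{N_3}V)$ for linear subspaces $N_2,N_3$. Taking $z$ as origin, this holds in the following two cases.
\begin{enumerate}[\rm(a)]
\item The triple is a direct sum of triples in each of which two Lagrangians coincide.
\item $L_2=(L_1\cap L_2)+(L_2\cap L_3)$.
\end{enumerate}
Case (a) follows from the normal form $(V,T^*_NV)$ of a pair. In case (b), put $(L_1,L_3)$ in this normal form. The space $N=L_1\cap L_3$ is orthogonal to $L_2$, hence contained in it. So $L_2$ is the sum of a subspace of $V$ and a subspace of $V^*$, that is, a conormal bundle.

\begin{proposition}\label{pro:compose}
Let $F_i$, $i=1,2,3$, be simple at $z$ along affine Lagrangians $L_i$, with the same height. Put $\shh_{ij}=\shom(F_i,F_j)$. The following holds in a neighborhood of $z$.
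\begin{enumerate}[\rm(i)]
\item $\shh_{ij}$ is an invertible local system on $L_i\cap L_j$, and the identity of $F_i$ induces $\cor_{L_i}\simeq\shh_{ii}$.
\item Let $Z=L_1\cap L_2\cap L_3$. Composition factors through
\[
\mu_{123}\colon\shh_{12}\otimes\shh_{23}\to\Gamma_Z\shh_{13},
\]
a morphism of invertible local systems on $Z$. It is an isomorphism if the triple is split.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By Proposition~\ref{pro:simple} we may assume $F_i=\cor_V$ and $F_j=\cor_N$. Then apply Lemma~\ref{lem:zero}~(i).

\step{ii} The factorization exists because the source is supported on $Z$. In the split case we may assume that the $F_i$ are $\cor_V,\cor_{N_2},\cor_{N_3}$, so that $Z=N_2\cap N_3$. Let $r$ be the codimension of $Z$ in $N_3$, and let $\gamma\colon\cor_{N_2}\to\cor_Z\to\cor_{N_3}[r]$ be restriction followed by the Gysin morphism. By the naturality in Lemma~\ref{lem:zero}~(i), composition with $\gamma$, as a morphism $\shh_{12}\to\shh_{13}[r]$, is $\gamma$ itself. So $\mu_{123}(1\otimes\gamma)$ is the Thom class, which generates $\Gamma_Z\cor_{N_3}[r]$. Thus $\mu_{123}$ is a split epimorphism between invertible local systems, hence an isomorphism.
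\end{proof}

\section{Quantization of symplectic homeomorphisms}\label{sec:quant}

Let $X=\R^n$ and $E=T^*X$. We identify $T^*(X\times X)$ with $E\times E$ by using the antipodal map on the second factor. If $K$ is a quantization of $\Psi$, then $\Ad_K\colon F\mapsto K\circ F\circ K^{-1}$ is a quantization of $\Psi\times\Psi$.

\subsubsection*{Exchange of two factors}
\begin{proposition}\label{pro:swap}
Let $K_j$ be quantizations of symplectomorphisms $\Psi_j$ of $E$ which converge uniformly to the identity on the ball $B(a,2r)$, and let $W=B(a,r)$.
\begin{enumerate}[\rm(i)]
\item Let $F_j\in\sht(E\times T^*Y)$ and $F'_j\in\sht(E\times T^*Y')$ be such that $\ms(F_j)$ and $\ms(F_j')$ project into $\overline W$. Then
\[
(K_j\circ F_j)\boxtimes F'_j\ \sim\ F_j\boxtimes(K_j\circ F'_j).
\]
\item For $O=W\times W$ we have $q_O\Ad_{K_j}\iota_O\sim\id$.
\end{enumerate}
\end{proposition}
\begin{proof}
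(i) We may assume $a=0$. Consider the diffeomorphism
\[
R(x,x',\theta)=(x\cos\theta+x'\sin\theta,\ -x\sin\theta+x'\cos\theta,\ \theta)
\]
of $X\times X\times\R$, and put
\[
G_j=R^{-1}\bigl(K_j\circ R_*(F_j\boxtimes F'_j\boxtimes\cor_\R)\bigr),
\]
where $K_j$ acts on the first variable. The restrictions of $G_j$ to $\theta=0$ and $\theta=\pi/2$ are the two sides of (i).

The cotangent lift of $R$ rotates $(z,z')\in E\times E$, and adds the angular momentum $\pm\omega(z,z')$ to the variable $\eta$ dual to $\theta$. The rotations send $\overline W\times\overline W$ into $B(0,2r)^2$. So on $\ms(G_j)$ we have
\[
|\eta|\le\sup_{z,z'\in B(0,2r)}|\omega(\Psi_j(z)-z,z')|.
\]
This bound tends to $0$, and we conclude by Lemma~\ref{lem:propag}.

\step{ii} Apply (i) with $F_j=F_j'=P_W$. We get $K_j\boxtimes\Delta\sim\Delta\boxtimes K_j$ on $(E\times W)^2$. Composing the second factor with $K_j^{-1}$ on the left gives $K_j\boxtimes K_j^{-1}\sim\Delta\boxtimes\Delta$ on $(E\times W)^2$, hence on $W^4$. Up to the same reordering of the four variables, these are the kernels of $\Ad_{K_j}$ and of the identity.
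\end{proof}

\subsubsection*{Passage to the limit}
For $g$ in the symmetric group $\sym_m$, let $\Gamma_g\in\sht((E\times E)^m)$ be the kernel of the permutation $g$ of $X^m$. It is the constant sheaf on a linear subspace, and it is simple along
\[
L_g=\{(gb,b)\,;\ b\in E^m\}\subset E^m\times E^m=(E\times E)^m .
\]
Since $K^{\boxtimes m}$ commutes with permutations, we have $\Ad_K^{\otimes m}(\Gamma_g)\simeq\Gamma_g$.

\begin{theorem}\label{th:quant}
Let $\varphi$ be a symplectic homeomorphism defined near $a\in E$. For a small neighborhood $W$ of $a$, there is an equivalence
\[
\Phi_\varphi\colon\sht(W\times W)\to\sht(\varphi(W)\times\varphi(W))
\]
with the following properties.
\begin{enumerate}[\rm(a)]
\item $\ms(\Phi_\varphi F)=(\varphi\times\varphi)(\ms F)$ for all $F$. In particular $\Phi_\varphi$ can be restricted to open subsets.
\item For $b\in W$, the germ of $\Phi_\varphi$ at $(b,b)$ depends up to isomorphism only on the germ of $\varphi$ at $b$. These germs satisfy $\Phi_{\varphi'\varphi}\simeq\Phi_{\varphi'}\Phi_\varphi$.
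\item If $\varphi$ is the restriction of a symplectomorphism with quantization $K$, then the germs of $\Phi_\varphi$ and $\Ad_K$ are isomorphic.
\item For all $m$ and $g\in\sym_m$, $\Phi_\varphi^{\otimes m}(\Gamma_g)\simeq\Gamma_g$ near $(\varphi(a),\dots,\varphi(a))$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Choose compactly supported Hamiltonian diffeomorphisms $\Psi_j$ converging uniformly to $\varphi$ near $a$. By degree theory, $\Psi_j^{-1}$ converges uniformly to $\varphi^{-1}$ near $\varphi(a)$. Choose quantizations $K_j$ and put $A_j=\Ad_{K_j}$.

By Proposition~\ref{pro:swap}~(ii), there is a ball $W^+$ centered at $a$ such that, with $O^+=W^+\times W^+$,
\[
q_{O^+}A_{l_i}^{-1}A_{j_i}\iota_{O^+}\sim\id\quad\text{for all sequences }j_i,l_i\to\infty .
\]
Let $W\Subset W^+$, $O=W\times W$ and $O'=\varphi(W)\times\varphi(W)$. For large $l$ the functor $q_{O'}A_l$ factors through $q_{O^+}$. Hence $q_{O'}A_{j_i}\iota_O\sim q_{O'}A_{l_i}\iota_O$. By Lemma~\ref{lem:limits}~(iii), after extraction, there is a functor $\Phi\colon\sht(O)\to\sht(O')$ with $q_{O'}A_j\iota_O\sim\Phi$. We call any functor obtained in this way a \emph{limit for $\varphi$}.

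\step{ii} Let $F\in\sht(O)$ and $z\in O\setminus\ms(F)$. For large $j$, the object $A_j\iota_OF$ vanishes on a fixed neighborhood of $(\varphi\times\varphi)(z)$. So does $\Phi F$, by Lemma~\ref{lem:limits}~(ii). Hence $\ms(\Phi F)\subset(\varphi\times\varphi)(\ms F)$. It follows that $\Phi$ descends to open subsets of $O$, and that its restriction to $W_1\times W_1$, for $W_1\subset W$, is again a limit for $\varphi$.

\step{iii} Let $O''\Subset O'$ and let $F_j$ be any sequence in $\sht(E\times E)$. The cone of $\iota_Oq_OF_j\to F_j$ vanishes on $O$. So its image by $A_j$ vanishes on $O''$ for large $j$, and we obtain
\begin{equation}\label{eq:conv}
A_jF_j\sim\Phi(q_OF_j)\quad\text{on }O''.
\end{equation}
The same argument applies to objects depending on additional variables, and to $A_j^{\otimes m}$ and $\Phi^{\otimes m}$. Applied to kernels, it shows that the composite of a limit for $\varphi'$ and a limit for $\varphi$ is, after shrinking, a limit for $\varphi'\varphi$.

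\step{iv} A limit for the identity is $\sim\id$ near each point $(b,b)$, by Proposition~\ref{pro:swap}~(ii). The kernel of $\id$ is simple, so this limit is isomorphic to $\id$ near $(b,b)$, by Proposition~\ref{pro:simple}~(i). With (iii), we deduce that the germs of any limit for $\varphi$ and of any limit for $\varphi^{-1}$ are inverse to each other. This proves (a) and (b), after shrinking $W$. A constant sequence gives (c).

Finally, \eqref{eq:conv} gives $\Phi^{\otimes m}(\Gamma_g)\sim A_j^{\otimes m}(\Gamma_g)\simeq\Gamma_g$ near $(\varphi(a),\dots,\varphi(a))$. So (d) follows from Proposition~\ref{pro:simple}~(i).
\end{proof}

\section{Gluing and permutation kernels}\label{sec:glue}

From now on $M$ is a topological symplectic manifold of dimension $2n$. We ignore questions of universes. Sheaves on $M$ are hypercomplete, so isomorphisms can be checked on stalks.

\subsubsection*{The category of kernels}
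A \emph{model} on an open set $U\subset M$ is a pair $(\shc,D)$, where $\shc$ is a presheaf of $\sht$-modules on $U\times U$ whose restriction functors are localizations, and $D\in\shc(U\times U)$. Models and their equivalences form a presheaf of spaces on $M$. Let $\shq$ be the associated sheaf. Each chart $U\to E$ defines a model, with $\shc(O)=\sht(O)$ and $D=\Delta$.

\begin{proposition}\label{pro:glue}
The models of the charts glue, by means of the functors $\Phi_\varphi$, to a canonical global section of $\shq$.
\end{proposition}
\begin{proof}
Consider the stalk at $x$ of the sheaf of equivalences between two chart models $(\shc,D)$ and $(\shc',D')$. It maps to the space of germs of support-preserving equivalences $\Phi\colon\shc\to\shc'$. The fibre over $\Phi$ is the space of isomorphisms $\Phi(D)\simeq D'$. The loop space of the base acts on this fibre through the map of stalks $\Aut(\id)\to\Aut(\Delta)$. This map is an equivalence, because both endomorphism rings are $\cor$, by~\eqref{eq:kunneth} and Proposition~\ref{pro:compose}~(i).

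Hence the stalk is discrete. It is the set of isomorphism classes of germs $\Phi$ for which $\Phi(D)$ is isomorphic to $D'$. The chart models therefore generate an ordinary stack in groupoids inside $\shq$. Theorem~\ref{th:quant}~(a), (b), and (d) for $m=1$, provides a descent datum in this stack.
\end{proof}

Let $\delta\colon M\to(M\times M)^m$ be the diagonal embedding; we identify $M$ with its image. A model on $U$ gives a presheaf $O_1\times\dots\times O_m\mapsto\shc(O_1)\otimes_\sht\dots\otimes_\sht\shc(O_m)$ on product open sets. The associated sheaf of categories on $(U\times U)^m$ is $\sym_m$-equivariant and contains the equivariant object $D^{\otimes m}$. For a chart, it is the sheaf associated with $O\mapsto\sht(O)$, by~\eqref{eq:kunneth}.

Equivariant sheaves of categories satisfy descent. Moreover, a section along a closed subset of a paracompact space extends to a neighborhood~\cite[Cor.~7.1.5.6]{Lu}. So Proposition~\ref{pro:glue} yields an equivariant sheaf of categories $\shd$ on a neighborhood of $M$ in $(M\times M)^m$, with an equivariant object $\Gamma_1$. In what follows, objects of $\shd$ and sheaves are germs along $M$, and group actions are homotopy coherent. We write $L_g=\{(gb,b)\,;\ b\in M^m\}$.

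\subsubsection*{Permutation kernels}
An object of $\shd$ is \emph{of type $g$} if, near each point of $M$, it is isomorphic in a chart to a shift of $\Gamma_g$. By Theorem~\ref{th:quant}~(d), this does not depend on the chart. If $G$ is of type $g$, then $\shom(\Gamma_1,G)|_M$ is an invertible local system.

\begin{proposition}\label{pro:objects}
There is a canonical $\sym_m$-equivariant family $(G_g)_{g\in\sym_m}$ of objects of $\shd$, with $G_g$ of type $g$. Here $\sym_m$ acts on the indices by conjugation.
\end{proposition}
\begin{proof}
Consider the sheaf of spaces on $M$ whose sections are the pairs $(G,u)$, with $G$ of type $g$ and $u$ a generator of $\shom(\Gamma_1,G)|_M$. Its stalks are nonempty. For two germs $(G,u)$ and $(G',u')$, the objects $G$ and $G'$ are isomorphic, and composition with $u$ is an isomorphism $\shom(G,G')_x\to\shom(\Gamma_1,G')_x$, by Proposition~\ref{pro:compose}~(i). So the stalks are contractible. The product of these sheaves over all $g$ is equivariant and final. It therefore has a contractible space of equivariant sections.
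\end{proof}

Put $\shh_{g,h}=\shom(G_g,G_h)$. Proposition~\ref{pro:compose} applies to these sheaves, since its assertions are local. In particular $\shh_{g,h}$ is an invertible local system on $L_g\cap L_h$, which is the fixed set of $g^{-1}h$ in $M^m$.

Let $m\ge3$ be odd, let $\sigma=(1\,2\cdots m)$, and let $C$ be the group generated by $\sigma$. We define a $C$-equivariant invertible local system on $M$ by
\[
\shn_m=\shh_{\sigma^{-1},\sigma}\otimes\shh_{\sigma^{-1},1}^{-1}\otimes\shh_{1,\sigma}^{-1}.
\]
By construction, it is preserved by symplectic homeomorphisms and by restriction to open subsets.

\subsubsection*{The smooth case}
For a vector bundle $\nu$, let $S^\nu$ be the associated local system of sphere spectra.

\begin{proposition}\label{pro:smooth}
There is a faithful character $\zeta$ of $C$ such that, for every smooth symplectic manifold $M$,
\[
\shn_m\simeq S^\nu,\qquad \nu=TM\otimes_\C\bigl(\zeta\oplus\zeta^2\oplus\dots\oplus\zeta^{(m-1)/2}\bigr).
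\]
\end{proposition}
\begin{proof}
(i) Let $w$ be a Weinstein symplectomorphism from a neighborhood of the diagonal in $M\times M$ to a neighborhood of the zero-section in $T^*M$. We choose it with differential $(a,b)\mapsto(\frac{a+b}2;\pm\omega(a-b,\cdot))$ along the diagonal. The categories $\sht(w(O))$ and the object $\cor_M$ define a global section of $\shq$.

In a Darboux chart, quantize the germ of $w$ at a point of the diagonal. By Proposition~\ref{pro:simple}~(i), we can normalize the quantization so that it sends $\Delta$ to $\cor_M$. By Proposition~\ref{pro:simple}~(iii), the resulting germ of functor is unique up to isomorphism, and it is compatible with the changes of charts $\Ad_K$. So this global section is that of Proposition~\ref{pro:glue}. Thus $\shd$ is associated with $O\mapsto\sht(O)$ on $T^*(M^m)$, with its natural action of $\sym_m$.

\step{ii} Let $g\in\{\sigma^{-1},1,\sigma\}$. Since $m$ is odd, $1+g$ is invertible on $(T_xM)^m$. Hence, near $M$, the image of $L_g$ in $T^*(M^m)$ is the graph of $df_g$, for a unique function $f_g$ vanishing on $M$. This function is $C$-invariant and critical along $M$, with Hessian
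\[
Q_g(z)=\pm2\,\omega\bigl((g-1)(g+1)^{-1}z,z\bigr).
\]
In particular $Q_1=0$ and $Q_{\sigma^{-1}}=-Q_\sigma$. Choose a compatible almost complex structure. Then $(TM)^m$ is a sum of copies of $TM$ on which $\sigma$ acts by $e^{2\pi ij/m}$, $0\le j<m$. On the $j$-th copy, $Q_\sigma$ is $2\tan(\pi j/m)|z|^2$, up to an overall sign fixed by the conventions.

Consequently the three functions $f_{\sigma^{-1}}-f_1$, $f_1-f_\sigma$ and $f_{\sigma^{-1}}-f_\sigma$ are Morse--Bott along $M$. They have the same negative bundle, which is $\nu$ for $\zeta(\sigma)=e^{\pm2\pi i/m}$.

\step{iii} Put $F_g=\cor_{\{t+f_g\ge0\}}$. By Proposition~\ref{pro:simple}, it is an equivariant object of type $g$. So along $M$ it differs from $G_g$ by an equivariant invertible local system. These local systems cancel in $\shn_m$, and we may compute $\shn_m$ with the $F_g$.

For $g\neq h$, the sheaf on $M^m$ of morphisms from $F_g$ to $F_h$ is $\Gamma_{\{f_g\ge f_h\}}\cor$. We get an equivariant morphism
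\begin{equation}\label{eq:morse}
(\Gamma_{\{f_g\ge f_h\}}\cor)|_M\longrightarrow\shom(F_g,F_h)|_M .
\end{equation}
For each of our three pairs $(g,h)$, the source is $S^{-\nu}$: restrict to an invariant disc bundle in $\nu$ and use the Morse--Bott lemma. It remains to prove that~\eqref{eq:morse} is an isomorphism.

\step{iv} On stalks, \eqref{eq:morse} is a map between sphere spectra. After a change of variables we may assume $F_g=\cor_V$ and work at $p$. The stalk of the source is then the stalk at $(0,0)\in V\times\R$ of the internal Hom from $\cor_V$ to $F_h$. A germ of morphism which vanishes near $p$ vanishes on small lenses, by~\eqref{eq:lens}. As a lens coincides with $\cor_V$ near $(0,0)$, this germ is zero.

So our map is injective on homotopy groups. The same argument works after tensoring $F_h$ with a Moore spectrum. A map between sphere spectra which is injective on homotopy modulo every prime is an equivalence.
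\end{proof}

\section{The symplectic class and the Chern classes}\label{sec:classes}

We call a cohomology class, defined on all topological symplectic manifolds, \emph{natural} if it is preserved by symplectic homeomorphisms and by restriction to open subsets.

\subsubsection*{The symplectic class}
Let $\mathbb A$ be the space of real sequences modulo those which tend to $0$. It contains $\R$ as the constant sequences.

\begin{proposition}\label{pro:omega}
There is a natural class in $H^2(M;\mathbb A)$ which equals $[\omega]$ when $M$ is smooth.
\end{proposition}
\begin{proof}
In this proof we extend coefficients to the field $\mathbb F_2$. Quantizations are those of~\cite{GKS}, up to translation.

\step{i} A \emph{test} at $a\in E$ is a pair $(F,\lambda)$ deduced, by a translation of $E$, from a small lens $F_f$ and the direct image functor $\sht(E)\to\sht$ shifted by $n$. Thus $\lambda(F)$ is the constant sheaf on $[0,h[$, with $h=\max f$.

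For a quantization $K$, the object $\lambda(K\circ F)$ has compact support. After a generic small translation in the fibres of $E$, it is locally constant outside a finite set. So, up to an arbitrarily small error, it is a sum of shifted constant sheaves on intervals $[b,b+l[$, called bars. The relation $\sim$ matches bars up to errors tending to $0$, by the stability theorem for barcodes. The convolution of bars $[b,b+l[$ and $[b',b'+l'[$ consists of two bars of length $\min(l,l')$, the first of which starts at $b+b'$.

\step{ii} Say that a sequence $K=(K_j)$ is \emph{neutral} at $a$ if the underlying maps converge uniformly to the identity near $a$. For a small test, Proposition~\ref{pro:swap}~(i) gives $(K_j\circ F)\boxtimes(K_j^{-1}\circ F)\sim F\boxtimes F$. Apply $\lambda\otimes\lambda$. We find that $\lambda(K_j\circ F)$ has one bar of length at least $h/2$, while the lengths of its other bars tend to $0$. The left ends of these long bars define $c(K)\in\mathbb A$.

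Proposition~\ref{pro:swap}~(i), applied to two tests, shows that $c(K)$ is independent of the test and locally constant in $a$. If $K'$ is also neutral, the relation $(K_jK'_j\circ F)\boxtimes F\sim(K_j\circ F)\boxtimes(K'_j\circ F)$ gives $c(KK')=c(K)+c(K')$.

Now let $L_j$ quantize maps converging near $a$ to a homeomorphism $\varphi$, and let $F'$ be a small test at $\varphi(a)$. Apply Proposition~\ref{pro:swap}~(i) to $L_j^{-1}\circ F'$ and $F$. We get $(L_jK_jL_j^{-1}\circ F')\boxtimes F\sim F'\boxtimes(K_j\circ F)$, whence $c(LKL^{-1})=c(K)$.

\step{iii} After refining the atlas, choose sequences $K^{\alpha\beta}$ quantizing approximations of the transition maps. On triple overlaps, $K^{\alpha\beta}K^{\beta\gamma}(K^{\alpha\gamma})^{-1}$ is neutral. By (ii), its invariant $c$ is a \v Cech $2$-cocycle. Other choices change the $K^{\alpha\beta}$ by neutral sequences, and the cocycle by a coboundary. So its class is natural.

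For a smooth atlas, take constant sequences. The homogeneous lift of a triple product is then a translation $t\mapsto t+c_{\alpha\beta\gamma}$. Reading the ends of the bar on the microsupport shows that its invariant $c$ is $c_{\alpha\beta\gamma}$. The lift of a transition map adds to $t$ a primitive of the difference between the Liouville forms of the two charts. So $(c_{\alpha\beta\gamma})$ is the \v Cech--de Rham cocycle of $\omega$, up to a universal sign.
\end{proof}

\subsubsection*{The odd Newton classes}
For a complex vector bundle with Chern roots $x_1,\dots,x_n$, let $s_i=x_1^i+\dots+x_n^i$. It is an integral polynomial in the Chern classes.

\begin{proposition}\label{pro:newton}
For $i$ odd and $m=3^r$, there is a natural class $s_i^{(m)}(M)\in H^{2i}(M;\Z/m)$ which is the reduction of $s_i(TM)$ when $M$ is smooth.
\end{proposition}
\begin{proof}
(i) Let $H\subset C$ be the subgroup of order $3$, and complete all spectra at $3$. We use two facts about the Tate construction. First, for a representation $\nu$ of $C$, the natural map $S^{\nu^H}\to(S^\nu)^{tH}$ is an equivalence. This is the Segal conjecture for $H$, proved by Gunawardena; see~\cite[Th.~III.1.7]{NS}. Second, $Y^{tC}\simeq(Y^{tH})^{hC/H}$ for a bounded below spectrum $Y$ with an action of $C$~\cite[Lem.~II.4.1]{NS}.

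\step{ii} By Proposition~\ref{pro:smooth} applied in charts, $\shn_m$ is locally a representation sphere. So the fibrewise Tate construction $\shn_m^{tH}$ is an invertible local system with an action of $C/H$. Put $\shn'=\shn_m\otimes(\shn_m^{tH})^{-1}$. Then $\shn'^{\,tH}$ is canonically trivial. By the second fact, its unit section gives a section of $(\shn'\otimes H\Z/m)^{tC}$ over $M$.

Let $J=\{j\,;\ 1\le j\le(m-1)/2,\ 3\nmid j\}$ and $d=n|J|$. We have $\shn'\otimes H\Z/m\simeq\Lambda[2d]$, where $\Lambda$ is a rank one local system of $\Z/m$-modules on $M$ with trivial action of $C$. The Tate cohomology of $C$ with coefficients in $\Z/m$ is $\Z/m[u^{\pm1},v]/(v^2)$, with $u=c_1(\zeta)$ and $v$ of degree $1$. Setting $v=0$, our section gives a class
\[
p_0u^d+p_1u^{d-1}+\cdots,\qquad p_i\in H^{2i}(M;\Lambda).
\]
If $\shn_m=S^\nu$, then $\shn'=S^{\nu/\nu^H}$, and the unit section comes from the zero-section $S^0\to S^{\nu/\nu^H}$. So in this case the class is the equivariant Euler class of $\nu/\nu^H$. Applying this in charts, we see that $p_0$ trivializes $\Lambda$. We obtain natural classes $P_i=p_i/p_0\in H^{2i}(M;\Z/m)$. For smooth $M$, Proposition~\ref{pro:smooth} gives
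\[
1+P_1+P_2+\dots=\prod_{j\in J}\ \prod_{a=1}^n\,(1+j^{-1}x_a).
\]

\step{iii} For smooth $M$, the $i$-th Newton polynomial in $P_1,P_2,\dots$ is therefore $\bigl(\sum_{j\in J}j^{-i}\bigr)s_i(TM)$. Since $(m-1)/2\equiv1\pmod3$, the set $J$ has one more element congruent to $1$ than to $-1$ modulo $3$. So for $i$ odd, $\sum_{j\in J}j^{-i}$ is a unit of $\Z/m$. We define $s_i^{(m)}(M)$ by dividing the Newton polynomial by this unit.
\end{proof}

\begin{theorem}\label{th:main}
There are natural classes $[\omega]\in H^2(M;\R)$ and $c_i(M)\in H^{2i}(M;\Q)$ on topological symplectic manifolds which are the usual ones on smooth symplectic manifolds.

In particular, a symplectic homeomorphism $\varphi\colon(M,\omega)\to(M',\omega')$ between smooth symplectic manifolds satisfies $\varphi^*[\omega']=[\omega]$, and $\varphi^*c_i(M')=c_i(M)$ in rational cohomology for all $i$.
\end{theorem}
\begin{proof}
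Fix once and for all a linear retraction $\mathbb A\to\R$, a $\Q$-linear retraction $\Q_3\to\Q$, and a non-principal ultrafilter on the integers $r\geq1$. The first retraction and Proposition~\ref{pro:omega} give $[\omega]$.

Let $i$ be odd and $z\in H_{2i}(M;\Z)$. The residues $\langle s_i^{(3^r)}(M),z\rangle\in\Z/3^r$ have a limit in $\Z_3$ along the ultrafilter, and this limit is additive in $z$. With the second retraction we get a natural class $s_i(M)\in\Hom(H_{2i}(M;\Z),\Q)=H^{2i}(M;\Q)$. It equals $s_i(TM)$ when $M$ is smooth.

For $i$ even, $s_i(TM)$ is a polynomial in the rational Pontryagin classes. These are natural classes of topological manifolds~\cite{No,KiS}, and we use the same polynomial to define $s_i(M)$. Newton's formulas now define the $c_i(M)$.
\end{proof}

The classes of Propositions~\ref{pro:omega} and~\ref{pro:newton} involve no choice. The three auxiliary choices above only serve to obtain real and rational coefficients on non-smooth manifolds.

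\begin{corollary}
Two closed symplectic manifolds which are symplectically homeomorphic have the same Chern numbers. Hence they are complex cobordant.
\end{corollary}

For example, $U(4)/(U(2)\times U(1)\times U(1))$ carries two K\"ahler structures with different values of $c_1^5$~\cite{BH}. They are not symplectically homeomorphic, for any choice of K\"ahler forms.

\section{Hirzebruch's congruence}\label{sec:cong}

\subsubsection*{A square root of $-1$}
An \emph{Euler datum} on $M$ is an invertible local system $\shn$ together with a section $s\colon\cor\to\shn$. A morphism $\ell\to\ell'$ of invertible local systems defines one, with $\shn=\ell'\otimes\ell^{-1}$.

Let $e_M$ be the datum defined by $\Gamma_M\cor_{M\times M}\to\cor_{M\times M}$, restricted to the diagonal. The group $\Z/2$ acts on it by exchanging the factors. For any smooth structure on $M$, an equivariant tubular neighborhood identifies $e_M$ with the zero-section $S^0\to S^{TM}$, and the exchange with $-1$.

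\begin{proposition}\label{pro:sqrt}
On a topological symplectic manifold $M$, the action of $\Z/2$ on $e_M$ extends to an action of $\Z/4$.
\end{proposition}
\begin{proof}
(i) Take $m=4$ and $\sigma=(1\,2\,3\,4)$. The morphism
\[
\mu_{1,\sigma,\sigma^2}\colon\shh_{1,\sigma}\otimes\shh_{\sigma,\sigma^2}\to\Gamma_M\shh_{1,\sigma^2}
\]
defines an Euler datum on $M$, equivariant under the group generated by $\sigma$. We identify it with $e_M$, equivariantly for $\sigma^2=(1\,3)(2\,4)$.

\step{ii} Let $\alpha=(1\,2)(3\,4)$. It commutes with $\sigma^2$, and we have $\alpha^{-1}\sigma=(2\,4)$ and $\alpha^{-1}\sigma^2=(1\,4)(2\,3)$. The fixed space of $(2\,4)$ in $E^4$ is transverse to those of $\alpha$ and of $(1\,4)(2\,3)$. So, in a chart, the triples of Lagrangians indexed by $(1,\alpha,\sigma)$ and $(\sigma,\alpha,\sigma^2)$ are split, by criterion (b) of Section~\ref{sec:simple}. The triples indexed by $(\alpha,\sigma,\alpha)$ and $(1,\alpha,\sigma^2)$ are split by criterion (a); for the latter, diagonalize $\alpha$ and $\sigma^2$ simultaneously.

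Proposition~\ref{pro:compose} thus gives $\sigma^2$-equivariant isomorphisms
\begin{gather*}
\shh_{1,\alpha}\otimes\shh_{\alpha,\sigma}\simeq\shh_{1,\sigma},\qquad
\shh_{\sigma,\alpha}\otimes\shh_{\alpha,\sigma^2}\simeq\shh_{\sigma,\sigma^2},\\
\shh_{\alpha,\sigma}\otimes\shh_{\sigma,\alpha}\simeq\Gamma_{L_\alpha\cap L_\sigma}\cor_{L_\alpha},\qquad
\shh_{1,\alpha}\otimes\shh_{\alpha,\sigma^2}\simeq\Gamma_M\shh_{1,\sigma^2}.
\end{gather*}

\step{iii} Consider the composition
\[
\shh_{1,\alpha}\otimes\shh_{\alpha,\sigma}\otimes\shh_{\sigma,\alpha}\otimes\shh_{\alpha,\sigma^2}\to\Gamma_M\shh_{1,\sigma^2}.
\]
By the first two isomorphisms, it is $\mu_{1,\sigma,\sigma^2}$. Composing the two middle factors first and using the last two isomorphisms, we see that it defines the same datum as $\Gamma_{L_\alpha\cap L_\sigma}\cor_{L_\alpha}\to\cor_{L_\alpha}$, restricted to $M$. Now $L_\alpha\simeq M^4$, the subset $L_\alpha\cap L_\sigma$ is $\{b_2=b_4\}$, and $\sigma^2$ exchanges $b_2$ and $b_4$. So this datum is $e_M$ with its action.
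\end{proof}

\subsubsection*{An invariant of automorphisms}
Let $M$ be a closed connected oriented smooth manifold of dimension $4l$, with $\chi(M)$ even. Let $R=\tau_{\le1}\cor$, so that $\pi_0R=\Z$ and $\pi_1R=\Z/2$.

An automorphism of $e_M$ consists of a map $g\colon M\to GL_1(\cor)$ and a path from $s$ to $gs$. Let $\mathcal A\subset\pi_0\Aut(e_M)$ be the subgroup on which $g$ becomes null-homotopic in $GL_1(R)$. This means that $g$ has degree $1$ and that its class in $H^1(M;\Z/2)$ vanishes. A null-homotopy closes the path into a loop in
\[
\Gamma(M;S^{TM}\otimes R)\simeq R\otimes\Sigma^\infty M_+ ,
\]
where the isomorphism is Poincar\'e duality. Projecting $M$ to a point, we get an element of $\pi_1R$. Changing the null-homotopy changes it by a multiple of $\chi(M)$, that is, by $0$. We obtain a homomorphism $\kappa\colon\mathcal A\to\Z/2$.

\begin{lemma}\label{lem:kappa}
Assume $-1\in\mathcal A$. Then $\kappa(-1)\equiv\frac12(\chi(M)+\sign(M))\pmod2$.
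\end{lemma}
\begin{proof}
(i) By~\cite{HH,Ma}, there are two vector fields $v_1,v_2$ on $M$ which are orthonormal outside an open ball $B$. Their index lies in $\pi_{4l-1}(V_{4l,2})$, where $V_{4l,2}$ is the Stiefel manifold. The fields $v_1\cos\theta+v_2\sin\theta$, $0\le\theta\le\pi$, join $v_1$ to $-v_1$ and vanish only in $B$. Multiplying them by a factor tending to infinity, we can compute $\kappa(-1)$ with sections supported in $B$. On $B$, complex coordinates give the null-homotopy $e^{i\theta}$ of $-1$.

Hence $\kappa(-1)$ is the image of the index under the homomorphism $\kappa_0\colon\pi_{4l-1}(V_{4l,2})\to\pi_{4l}(S^{4l-1})=\Z/2$ induced by the map
\[
(v_1,v_2)\longmapsto\bigl(\theta\mapsto e^{-i\theta}(v_1\cos\theta+v_2\sin\theta)\bigr)
\]
from $V_{4l,2}$ to the free loop space of $S^{4l-1}$. The homomorphism $\kappa_0$ vanishes on the section $v\mapsto(v,iv)$. On the fibre $S^{4l-2}$, where $v_1$ is fixed, it is the suspension $\pi_{4l-1}(S^{4l-2})\to\pi_{4l}(S^{4l-1})$, which is onto.

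\step{ii} Let $l>1$. Then $\pi_{4l-1}(V_{4l,2})\simeq\Z\oplus\Z/2$, and by~\cite{AD} the index is
\[
\bigl(\chi(M),\ \tfrac12(\chi(M)-(-1)^l\sign(M))\bigr).
\]
By (i), $\kappa_0$ is nonzero on the torsion subgroup. The lemma follows, because $\chi(M)$ and $\sign(M)$ are even.

\step{iii} Let $l=1$. Then $V_{4,2}=S^3\times S^2$, where the second factor records the positive orthogonal complex structure sending $v_1$ to $v_2$. By (i), $\kappa_0$ is the reduction modulo $2$ of the component in $\pi_3(S^2)$. By~\cite{HH}, this component of the index is $\pm\frac14(c^2-2\chi(M)-3\sign(M))$ for a characteristic class $c\in H^2(M;\Z)$. We conclude with $c^2\equiv\sign(M)\pmod8$.
\end{proof}

\begin{theorem}\label{th:congruence}
Let $M$ be a closed topological symplectic manifold of dimension $4l$ which is homeomorphic to a smooth manifold. Then
\[
\chi(M)\equiv(-1)^l\sign(M)\pmod4 .
\]
\end{theorem}
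\begin{proof}
(i) We may assume $M$ connected. Blowing up a small ball in a chart gives a topological symplectic structure on $M\#\overline{\C P}{}^{2l}$. This changes $\chi$ by $2l-1$ and the signature by $-1$, and so preserves $\chi-(-1)^l\sign$ modulo $4$. Hence we may assume that $\chi(M)$, and therefore $\sign(M)$, is even.

Let $I$ be the generator of the action of Proposition~\ref{pro:sqrt}. If $I\in\mathcal A$, then $\kappa(-1)=2\kappa(I)=0$, and Lemma~\ref{lem:kappa} gives the theorem. So it remains to prove that $I\in\mathcal A$.

\step{ii} Restrict the equivariant datum to a loop of $M$. We get a stable spherical fibration of rank $2n=4l$ with a section, on $Y=S^1\times B\Z/4$. Let $\epsilon\in H^{2n}(Y;\mathbb F_2)$ be its Euler class and $w_j$ its Stiefel--Whitney classes, so that $Sq^j\epsilon=w_j\epsilon$. Let $u$ generate $H^2(B\Z/4;\Z)$.

On $\mathrm{pt}\times B\Z/2$ the datum is that of $2n$ copies of the sign representation, whose Euler class is nonzero. So $\epsilon$ is $u^n$ plus a nilpotent class, and it is not a zero divisor. As $Sq^1$ vanishes on $H^*(Y;\mathbb F_2)$, we get $w_1=0$. Then $\epsilon$ lifts to $H^{2n}(Y;\Z)$, which is generated by $u^n$. Hence $\epsilon=u^n$. From $Sq^2u^n=nu^{n+1}=0$ we get $w_2=0$.

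Now restrict to the torus $S^1\times S^1\to Y$ given by the generator of $\Z/4$. The equality $w_1=0$ says that $I$ has degree $1$. The equality $w_2=0$ says that the class of $I$ in $H^1(M;\Z/2)$ vanishes on our loop. Hence $I\in\mathcal A$.
\end{proof}

\begin{corollary}
Let $M$ be a closed connected smooth $4$-manifold which is simply connected or has an indefinite intersection form. If $M$ carries a topological symplectic structure, then it has an almost complex structure inducing the same orientation.
\end{corollary}
\begin{proof}
By Wu's criterion~\cite{HH}, we need an integral lift $c$ of $w_2(M)$ with $c^2=2\chi(M)+3\sign(M)$. By Theorem~\ref{th:congruence}, this number is congruent to $\sign(M)$ modulo $8$. For an indefinite form, every such number is the square of a characteristic element, and we are done.

If $M$ is simply connected, the congruence says that $b^+$ is odd. If moreover the form is not indefinite, it is therefore positive definite of odd rank $b$, and it is diagonal by Donaldson's theorem~\cite{Do}. The class $c=(3,1,3,\dots,1,3)$ then has the required square $5b+4$.
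\end{proof}

\begin{corollary}
Let $M_1$ and $M_2$ be closed connected almost complex manifolds of dimension $4l$, with $\sign(M_1)+\sign(M_2)$ even. Then $M_1\#M_2$ has no topological symplectic structure.
\end{corollary}
\begin{proof}
Both summands satisfy Hirzebruch's congruence. So $\chi-(-1)^l\sign\equiv2\pmod4$ on the connected sum. Since the signature is even, this remains true for the opposite orientation.
\end{proof}

This applies to $M\#M$ for every closed connected symplectic manifold $M$ whose dimension is divisible by four.

\begin{thebibliography}{AIKL}
\small
\bibitem[AI20]{AI20} T.~Asano and Y.~Ike, \emph{Persistence-like distance on Tamarkin's category and symplectic displacement energy}, J. Symplectic Geom. 18 (2020).
\bibitem[AI24]{AI24} T.~Asano and Y.~Ike, \emph{Completeness of derived interleaving distances and sheaf quantization of non-smooth objects}, Math. Ann. 390 (2024).
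\bibitem[AIKL]{AIKL} T.~Asano, Y.~Ike, C.~Kuo and W.~Li, \emph{$C^0$-rigidity of Legendrians and coisotropics via sheaf quantization}, arXiv:2510.01746.
\bibitem[AD]{AD} M.~Atiyah and J.~Dupont, \emph{Vector fields with finite singularities}, Acta Math. 128 (1972).
\bibitem[BH]{BH} A.~Borel and F.~Hirzebruch, \emph{Characteristic classes and homogeneous spaces II}, Amer. J. Math. 81 (1959).
\bibitem[BHS]{BHS} L.~Buhovsky, V.~Humili\`ere and S.~Seyfaddini, \emph{The action spectrum and $C^0$ symplectic topology}, Math. Ann. 380 (2021).
\bibitem[BO]{BO} L.~Buhovsky and E.~Opshtein, \emph{Some quantitative results in $C^0$ symplectic geometry}, Invent. Math. 205 (2016).
\bibitem[CR]{CR} W.~Chen and Y.~Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. 248 (2004).
\bibitem[Ch]{Ch} S.-F.~Chiu, \emph{Nonsqueezing property of contact balls}, Duke Math. J. 166 (2017).
\bibitem[CZ]{CZ} D.~Cristofaro-Gardiner and Boyu Zhang, \emph{Topological symplectic manifolds and bi-Lipschitz structures}, preprint (2026).
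\bibitem[Do]{Do} S.~Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).
\bibitem[GKS]{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).
\bibitem[GS]{GS} S.~Guillermou and P.~Schapira, \emph{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, arXiv:1106.1576.
\bibitem[GV]{GV} S.~Guillermou and C.~Viterbo, \emph{The singular support of sheaves is $\gamma$-coisotropic}, Geom. Funct. Anal. 34 (2024).
\bibitem[HH]{HH} F.~Hirzebruch and H.~Hopf, \emph{Felder von Fl\"achenelementen in 4-dimensionalen Mannigfaltigkeiten}, Math. Ann. 136 (1958).
\bibitem[Jo]{Jo} D.~Joksimovi\'c, \emph{No symplectic-Lipschitz structures on $S^{2n\geq4}$}, arXiv:2106.04290.
\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren 292, Springer (1990).
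\bibitem[KiS]{KiS} R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88 (1977).
\bibitem[KSZ]{KSZ} C.~Kuo, V.~Shende and Bingyu Zhang, \emph{On the Hochschild cohomology of Tamarkin categories}, arXiv:2312.11447.
\bibitem[Lu]{Lu} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Studies 170 (2009).
\bibitem[Ma]{Ma} W.~Massey, \emph{On the Stiefel--Whitney classes of a manifold II}, Proc. Amer. Math. Soc. 13 (1962).
\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).
\bibitem[No]{No} S.~Novikov, \emph{Topological invariance of rational Pontrjagin classes}, Dokl. Akad. Nauk SSSR 163 (1965).
\bibitem[PS]{PS} P.~Polesello and P.~Schapira, \emph{Stacks of quantization-deformation modules on complex symplectic manifolds}, Int. Math. Res. Not. (2004).
\bibitem[RS]{RS} M.~Robalo and P.~Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. RIMS 54 (2018).
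\bibitem[Ta]{Ta} D.~Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.
\bibitem[Zh]{Zh} Bingyu Zhang, \emph{Non-linear microlocal cut-off functors}, arXiv:2406.02725.
\end{thebibliography}

\end{document}
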